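\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\T{\mathbb{T}}
\def\W{\mathbb{W}}
\def\B{\mathcal{B}}
\def\HH{\mathcal{H}}
\def\N{\mathcal{N}}
\def\OO{\mathcal{O}}
\def\RR{\mathcal{R}}
\def\e{\epsilon}
\def\vp{\varphi}
\def\n{\mathbf{n}}
\def\Op{\mathrm{Op}}

\title{Hecke Operators, Mirrors, and Nodal Domains on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Hecke eigenfunction of degree $l$ on the sphere has $\gg_\e l^{4/7-\e}$ nodal domains. The result is unconditional and holds for both parities of $l$. For even $l$, Magee had obtained the exponent $1/12$ under the generalized Lindel\"of hypothesis, and the exponent $1/4$ on average.
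\end{abstract}

\maketitle

\section{Introduction}

Let $S^2$ be the round unit sphere with its rotation invariant probability measure, and let $\HH_l\subset L^2(S^2)$ be the space of spherical harmonics of degree $l$. The nodal domains of a nonzero real $f\in\HH_l$ are the components of $\{f\neq0\}$, and their number is denoted by $\N(f)$. Courant's theorem gives $\N(f)\le(l+1)^2$, while Lewy \cite{LEWY} found harmonics of arbitrarily large degree with $\N(f)\le3$. This paper is about lower bounds for the harmonics that are singled out by arithmetic.

Let $\OO$ be the Hurwitz order in the Hamilton quaternions and $\OO(m)$ its set of elements of norm $m$. The unit group $\OO^\times$ has 24 elements. A nonzero quaternion $g$ rotates $S^2$, viewed as the set of pure quaternions of norm one, by $g.x=gxg^{-1}$. For odd $m$ define the normalized Hecke operator
\begin{equation*}
[\tau_mf](x)=\frac1{24\sqrt m}\sum_{g\in\OO(m)}f(g.x).
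\end{equation*}
These operators are self-adjoint, preserve each $\HH_l$, and satisfy
\begin{equation}\label{eq:recursion}
\tau_m\tau_n=\sum_{d\mid(m,n)}\tau_{mn/d^2},\qquad \tau_m1=m^{-1/2}\sum_{d\mid m}d .
\end{equation}
By a \emph{Hecke eigenfunction} of degree $l$ we mean a real unit vector $\vp\in\HH_l^{\OO^\times}$ with $\tau_m\vp=\lambda_\vp(m)\vp$ for all odd $m$. For $l\ge1$, the correspondence of Eichler and Jacquet--Langlands \cite{EICH,JL} matches these functions, taken up to sign, with the normalized newforms of weight $2l+2$ for $\Gamma_0(2)$. In particular the joint eigenspaces are lines, and $\HH_l^{\OO^\times}$ has an orthonormal basis $\B_l$ of $l/6+O(1)$ Hecke eigenfunctions. Deligne's theorem \cite{DEL} gives
\begin{equation}\label{eq:deligne}
|\lambda_\vp(p^a)|\le a+1\qquad(l\ge1,\ p\text{ an odd prime}).
\end{equation}

Hecke eigenfunctions are expected to resemble random spherical harmonics. These have on the order of $l^2$ nodal domains, as was predicted by Bogomolny and Schmit \cite{BS} and proved by Nazarov and Sodin \cite{NS}. The best lower bounds for Hecke eigenfunctions on the sphere that we know of in the literature are those of \cite{MAGEE}.

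\begin{thm}[Magee]\label{magee}
For large even $l$ one has $\sum_{\vp\in\B_l}\N(\vp)\gg_\e l^{5/4-\e}$. Under the generalized Lindel\"of hypothesis one also has $\N(\vp)\gg_\e l^{1/12-\e}$ for each $\vp\in\B_l$.
\end{thm}

There has been more activity on hyperbolic surfaces. Take an even Hecke--Maass cusp form of spectral parameter $t$ on the modular surface, and count the nodal domains that meet a compact piece of the imaginary axis. Ghosh, Reznikov and Sarnak \cite{GRS} found $t^{1/12-\e}$ of them under the Lindel\"of hypothesis, and Jung \cite{JUNG} found $t^{1/8-\e}$ for almost all forms. Zenz \cite{ZENZ} has recently obtained $t^{1/6-\e}$ for every form, unconditionally. The bound $t^{1-\e}$ follows from unproved moment estimates \cite{KI,KKL}. On arithmetic triangle surfaces, Jang and Jung \cite{JJ} proved growth without a rate. Both \cite{JJ} and \cite{ZENZ} rest on quantum unique ergodicity. Its analogue on the sphere was conjectured in \cite{BSSP} (see also \cite{NEL}), and we make no use of it.

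Our main results are as follows.

\begin{thm}[The number of nodal domains grows uniformly, with no hypothesis]\label{main}
Let $\e>0$. Every Hecke eigenfunction $\vp$ of degree $l$, even or odd, satisfies
\begin{equation*}
\N(\vp)\gg_\e l^{4/7-\e}.
\end{equation*}
\end{thm}

\begin{coro}\label{total}
For all large $l$ one has $\sum_{\vp\in\B_l}\N(\vp)\gg_\e l^{11/7-\e}$.
\end{coro}

This improves both parts of Theorem \ref{magee}. As in \cite{GRS,MAGEE}, the nodal domains come from sign changes along the fixed circle of a reflection, which we call a \emph{mirror}. Such a method can find at most $O(l)$ domains. The natural goal for it is the exponent $1$, and we do not reach this, still less the conjectured exponent $2$. The number $4/7$ enters only through Proposition \ref{sparsemass}, which says that a subset of a mirror made of $l^{4/7-\e}$ arcs of length $1/l$ carries no $L^2$ mass in the limit, apart from frequencies tangent to the mirror.

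We now sketch the proof. To $\vp$ one attaches a probability measure $\mu_\vp$ on the space of oriented great circles, which is again $S^2$. The first step (Proposition \ref{nonconc}) shows that $\mu_\vp$ gives little mass to any union of $Q^{2-\eta}$ caps of radius $1/Q$. The square root $u$ of its density satisfies $u\le(\tau_p+\tau_{p^2})u$, an inequality of the kind used by Bourgain and Lindenstrauss \cite{BL}. If $u$ were concentrated, then the Hecke operators averaged over primes would have many large eigenvalues, and a large sieve rules this out.

This controls the mass of $\vp$ on a mirror down to arcs of length $l^{-1/2}$. To get to arcs of length $1/l$ we use the amplifier of Iwaniec and Sarnak \cite{IS}, which was applied to geodesic restrictions by Marshall \cite{MAR}. It reduces the problem to an uncertainty principle: a harmonic cannot live on sparse subsets of two different great circles. Estimating the relevant kernel by its absolute value handles $l^{1/2-\e}$ arcs. For the Fourier transform this would be optimal, because of Dirac combs. Our phase is curved, and the first step ensures that the arcs are evenly spread. These two facts let us reach $4/7$ by refined decoupling.

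Finally, suppose that $\vp$ has few sign changes on each mirror. Then almost none of its mass is near a sign change, so the limits of $\mu_\vp$ obey the constraints that hold for nonnegative trigonometric polynomials. This way of detecting sign changes is related to the arguments in \cite{JJ,JY,ZENZ}. In those papers the limit measure is known. Here we use instead that $\vp$ has nine mirrors, and show that no probability measure satisfies the constraints from all nine.

\section{Mirrors and the topology of nodal domains}\label{mirrors}

The quaternion $1+\mathbf i$ normalizes $\OO$, and its square acts on $S^2$ as a unit does. It therefore induces an involution of $\HH_l^{\OO^\times}$ that commutes with every $\tau_m$. Since the joint eigenspaces are lines, this involution multiplies a Hecke eigenfunction $\vp$ by a sign. Together with $\OO^\times$ and the antipodal map, the quarter turn $1+\mathbf i$ generates the full symmetry group of the cube. So $\vp$ is either even or odd under each of the nine reflections in this group. The nine mirrors have unit normals
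\begin{equation*}
\pm\mathbf i,\quad\pm\mathbf j,\quad\pm\mathbf k,\quad
\frac{\pm\mathbf i\pm\mathbf j}{\sqrt2},\quad
\frac{\pm\mathbf j\pm\mathbf k}{\sqrt2},\quad
\frac{\pm\mathbf i\pm\mathbf k}{\sqrt2}.
\end{equation*}
The \emph{trace} of $\vp$ on a mirror is its restriction in the even case, and its normal derivative in the odd case. The next Lemma is a form of the topological argument of \cite{GRS}.

\begin{lemma}\label{topology}
If the trace of $\vp$ on a mirror changes sign $N$ times, then $\N(\vp)\ge1+N/2$.
\end{lemma}

\begin{proof}
We may assume $N\geq2$. Let $\n$ be a normal of the mirror. Let $F$ be the polynomial $\vp$ in the even case and $\vp/\langle\cdot,\n\rangle$ in the odd case. Choose $N$ points in cyclic order on the mirror at which $F$ alternates in sign. Sort them into blocks according to the component of $\{F\ne0\}$, in the closed hemisphere about $\n$, that contains them.

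By the Jordan curve theorem this partition is noncrossing. So some block consists of consecutive points, and it must be a single point. Deleting it together with a neighbor leaves $N-2$ alternating points and at least one block fewer. By induction there are at least $1+N/2$ blocks.

Different components meet different nodal domains of $\vp$. In the even case this is because a path in a nodal domain can be folded into the hemisphere. In the odd case it is because no nodal domain meets the mirror.
\end{proof}

\begin{lemma}\label{angle}
For every $x\in S^2$ some mirror has a unit normal $\n$ with $0.57\le\langle x,\n\rangle\le0.864$.
\end{lemma}

\begin{proof}
By symmetry let $x=a\mathbf i+b\mathbf j+c\mathbf k$ with $a\ge b\ge c\ge0$, so that $a\ge1/\sqrt3$. If $a\le0.86$, take $\n=\mathbf i$. Otherwise take $\n=(\mathbf i+\mathbf k)/\sqrt2$. Then $0.86<a+c\le a+\sqrt{(1-a^2)/2}$. The last expression decreases for $a\ge0.86$, and at $a=0.86$ it is less than $1.221<0.864\sqrt2$.
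\end{proof}

\section{Large sieve estimates}

We need a large sieve inequality with no loss of logarithms. The argument is of a standard type, compare \cite{DK,KM}, and the sieve weight is handled as in \cite[Appendix D]{GT}. We give the proof because our primes may be a small power of the conductor.

\begin{lemma}\label{sieve}
Given $\alpha,\kappa\in(0,1)$ there is $R$ such that the following holds for all large $Q$. Let $a\in\{1,2\}$ and let $\mathcal P$ be a set of primes in $[Q^\alpha,Q]$. Call a pair $(\psi,t)$, with $\psi\in\bigcup_{1\le j\le Q}\B_j$ and $|t|\le Q$, exceptional if
\begin{equation*}
\Big|\sum_{p\in\mathcal P}\lambda_\psi(p^a)p^{-1-it}\Big|\ge\kappa .
\end{equation*}
Then there are at most $R$ exceptional pairs with $t=0$. Moreover, the numbers $t$ that occur in exceptional pairs form a set of measure at most $2R(\log Q)^{-1/2}$.
\end{lemma}

\begin{proof}
Call $(\psi,t)$ and $(\psi',t')$ separated if $\psi\ne\psi'$ or $|t-t'|\ge(\log Q)^{-1/2}$. It suffices to show that there are no $R$ mutually separated exceptional pairs, for some constant $R$.

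Let $\pi_\psi$ be the $a$th symmetric power of the representation of $\mathrm{GL}_2$ attached to $\psi$. A newform for $\Gamma_0(2)$ is an unramified twist of the Steinberg representation at $2$, and is unramified at the odd primes. So it is not dihedral, and no two such newforms are twists of each other. By \cite{GJ} and \cite[Theorem 4.1.2]{RAM}, the $\pi_\psi$ are distinct self-dual cuspidal representations. Hence $L(s,\pi_\psi\times\pi_{\psi'})$ is holomorphic in $\Re s\ge3/4$, except for a simple pole at $s=1$ when $\psi=\psi'$. Away from that pole it is at most $(Q(2+|\Im s|))^{O(1)}$ there \cite[Chapter 5]{IK}.

Put $z=Q^\alpha$, $X=z^k$ and $Y=Q^{2k}$, where $k=k(\alpha)$ is a large integer. Fix a real $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. Throughout the proof $n$ runs over odd squarefree integers and $\mu$ is the M\"obius function. Put
\begin{equation*}
\nu(n)=\Big(\sum_{d\mid n}\mu(d)\chi\Big(\frac{\log d}{\log z}\Big)\Big)^2,\qquad
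w(n)=\frac{\nu(n)}n\big(e^{-n/Y}-e^{-n/X}\big),
\end{equation*}
and consider the vectors $e_{\psi,t}(n)=\lambda_\psi(n^a)n^{-it}$ in $\ell^2(w)$.

Write $\chi(u)=\int\hat\chi(\xi)e^{i\xi u}d\xi$. The Cauchy--Schwarz inequality gives
\begin{equation*}
\nu(n)\ll\int|\hat\chi(\xi)|\prod_{p\mid n}|1-p^{i\xi/\log z}|^2\,d\xi .
\end{equation*}
Since $e^{-n/Y}\ll_\alpha n^{-1/\log z}$, the bound \eqref{eq:deligne} yields
\begin{align}\label{eq:diag}
\|e_{\psi,t}\|^2&\ll_\alpha\int|\hat\chi(\xi)|\exp\Big(9\sum_p\frac{|1-p^{i\xi/\log z}|^2}{p^{1+1/\log z}}\Big)d\xi\\
&\ll\int|\hat\chi(\xi)|(2+|\xi|)^{36}d\xi\ll1.\nonumber
\end{align}
Here the sum over $p$ was split at $z^{1/(2+|\xi|)}$ and estimated by Mertens' theorem.

Next let $Z(s)=\sum_n\nu(n)\lambda_\psi(n^a)\lambda_{\psi'}(n^a)n^{-s}$. Expand $\nu$ and compare Euler products, using \eqref{eq:deligne}. This shows that $Z(s)$ is $L(s,\pi_\psi\times\pi_{\psi'})$ times a function that is holomorphic and $\ll z^{O(1)}$ in $\Re s\ge3/4$. Let $r$ be the residue of $Z$ at $1$, so that $r=0$ unless $\psi=\psi'$, and put $\Delta=t-t'$. Moving the contour to $\Re s=-1/4$ gives
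\begin{align*}
\langle e_{\psi,t},e_{\psi',t'}\rangle
&=\frac1{2\pi i}\int_{(1)}Z(1+i\Delta+s)\Gamma(s)(Y^s-X^s)\,ds\\
&=r\,\Gamma(-i\Delta)(Y^{-i\Delta}-X^{-i\Delta})+O(Q^{O(1)}X^{-1/4}).
\end{align*}
We choose $k$ so that the error is $O(1/Q)$. For $\Delta=0$ the main term means $r\log(Y/X)$, so \eqref{eq:diag} gives $r\ll_\alpha1/\log Q$. As $|\Gamma(-i\Delta)|\le1/|\Delta|$, separated pairs have inner product $o(1)$.

Finally let $b(n)=1/(nw(n))$ if $n$ is a product of $k$ distinct primes of $\mathcal P$, and $b(n)=0$ otherwise. For such $n$ we have $\nu(n)=1$ and $nw(n)\ge1/2$, so $\|b\|\ll_\alpha1$. Also
\begin{equation*}
\langle e_{\psi,t},b\rangle=\frac1{k!}\Big(\sum_{p\in\mathcal P}\lambda_\psi(p^a)p^{-1-it}\Big)^k+o(1).
\end{equation*}
Given $R$ separated exceptional pairs, add their vectors with suitable unimodular coefficients and pair the sum with $b$. We get $R\ll_{\alpha,\kappa}(R+o(R^2))^{1/2}$, which is false if $R$ is a large enough constant and $Q$ is large.
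\end{proof}

\section{Mass in the space of geodesics}

Let $e_l\in\HH_l$ be a unit highest weight vector for the rotations about $\mathbf k$. For $F\in\HH_l$ and $k\in\mathrm{SO}(3)$ put $\Phi_F(k)=\sqrt{2l+1}\,\langle F,ke_l\rangle$. By Schur orthogonality, $F\mapsto\Phi_F$ is an isometry. The modulus $|\Phi_F(k)|$ depends only on the point $x=k\mathbf k\in S^2$, which one thinks of as the pole of an oriented great circle. To a Hecke eigenfunction $\vp$ we attach the probability measure $\mu_\vp=|\Phi_\vp(x)|^2dx$ on $S^2$.

\begin{prop}[Small sets have small mass]\label{nonconc}
Let $\eta,\kappa\in(0,1)$, and let $Q$ be large in terms of $\eta$ and $\kappa$. If $A$ is a union of at most $Q^{2-\eta}$ caps of radius $1/Q$, then $\mu_\vp(A)\le\kappa$ for every Hecke eigenfunction $\vp$ of every degree.
\end{prop}

We deduce this from a statement about nonnegative functions.

\begin{lemma}[Key Lemma]\label{key}
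Let $\eta,\kappa\in(0,1)$, and let $Q$ be large in terms of $\eta$ and $\kappa$. Let $u\ge0$ be an $\OO^\times$-invariant function on $S^2$ with $\|u\|_2=1$ and Lipschitz constant at most $Q^3$. Suppose that
\begin{equation}\label{eq:sub}
u\le(\tau_p+\tau_{p^2})u\quad\text{for every odd prime }p.
\end{equation}
Then $\int_{\{u>Q^\eta\}}u^2\le\kappa$.
\end{lemma}

\begin{proof}
Suppose that the integral exceeds $\kappa$. Norms are $L^2$ norms, and $o(1)$ refers to $Q\to\infty$. Put $\delta=\sqrt\kappa/20$ and $P=Q^{\eta\delta^2/20}$. By the pigeonhole principle there is $H\in[Q^{\eta/3},Q^{\eta/2}]$ with
\begin{equation}\label{eq:gap}
\int_{\{H<u\le P^3H\}}u^2\le\delta^2 .
\end{equation}
Note that $P^4=o(H)$. Let $v=(u-H)_+$. Then $\kappa/2\le\|v\|^2\le1$, and $\{v\ne0\}$ has measure at most $H^{-2}$.

The following remark will be used more than once. Let $F$ be $\OO^\times$-invariant, with norm $O(1)$ and Lipschitz constant $O(Q^3)$, and suppose that $\{F\neq0\}$ has measure $O(P^4H^{-2})$. Let $m\le P^4$ be an odd prime or its square. Then
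\begin{equation}\label{eq:ends}
\text{the parts of $\tau_mF$ in degree $0$ and in degrees $>Q^4$ have norm $o(1)$.}
\end{equation}
Indeed $\tau_m1\ll P^2$, while the mean of $F$ is $O(P^2/H)$. The part of $F$ in degrees $>Q^4$ has norm at most $Q^{-4}\|\nabla F\|$, and \eqref{eq:deligne} applies to it.

\emph{Step 1: a common majorant.} For a prime $q\in(P^2,P^4]$ and an invariant $F\ge0$ define
\begin{equation*}
[W_qF](x)=\Big(\frac1q\sum_{g\in\OO^\times\backslash\OO(q)}F(g.x)^2\Big)^{1/2}.
\end{equation*}
The operation $W_q$ is monotone and subadditive, and $\|W_qF\|^2=(1+1/q)\|F\|^2$. We claim that there is a function $G\ge1$, independent of $q$, such that
\begin{equation}\label{eq:majorant}
\|G\|\le C(\eta,\kappa),\qquad\|(W_qv-G)_+\|\le3\delta .
\end{equation}

Let $m$ be odd and prime to $q$. Left ideals of $\OO$ are principal. So, by the Chinese remainder theorem, taking right divisors gives a bijection
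\begin{equation*}
\OO^\times\backslash\OO(qm)\to\big(\OO^\times\backslash\OO(q)\big)\times\big(\OO^\times\backslash\OO(m)\big).
\end{equation*}
This arranges the values $F(g.x)/\sqrt{qm}$, for $g\in\OO^\times\backslash\OO(qm)$, in a matrix with $q+1$ rows. The norm of the sum of its columns is $[W_q\tau_mF](x)$, and the sum of the norms of its columns is $[\tau_mW_qF](x)$. Hence $W_q\tau_mF\le\tau_mW_qF$.

Let $A$ be the average of $\tau_p+\tau_{p^2}$ over the primes $p\in(P,P^2]$, with weights proportional to $1/p$. Since $A1\le2P^2$, the hypothesis \eqref{eq:sub} gives $v\le Au\le Av+2P^2H$. Therefore $v\le Av+v_0$, where $v_0=\min(v,2P^2H)$. By \eqref{eq:gap} we have $\|v_0\|^2\le\delta^2+4P^{-2}$. It follows that
\begin{equation*}
W_qv\le AW_qv+W_qv_0,\qquad\|W_qv_0\|\le\delta+o(1).
\end{equation*}
Expand $AW_qv$ in Hecke eigenfunctions. By \eqref{eq:ends} only the degrees in $[1,Q^4]$ matter. The eigenfunctions on which $A$ has an eigenvalue of size at most $\delta$ contribute at most $\delta+o(1)$ in norm. By Lemma \ref{sieve}, with $Q^4$ in place of $Q$, there are $O_{\eta,\kappa}(1)$ other eigenfunctions $\psi$. Their eigenvalues have size at most $5$. So their contribution is bounded pointwise by $G=1+6\sum_\psi|\psi|$. This proves \eqref{eq:majorant}.

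\emph{Step 2: no such majorant exists.} Write $z_g=v(g.x)/\sqrt q$, so that $(W_qv)^2=\sum_gz_g^2$ and $\tau_qv=\sum_gz_g$. Put $c=\kappa/(20C)$, and choose $\beta\in C_c^\infty(0,\infty)$ with $\beta\ge0$ and $\beta=1$ on $[c,2]$. Treating the cases $W_qv>2G$ and $W_qv\le2G$ separately, we find
\begin{equation}\label{eq:three}
(W_qv)^2\le4(W_qv-G)_+^2+c\,G\,\tau_qv+2G\sum_gz_g\,\beta(z_g/G).
\end{equation}
The integral of the left side is at least $\kappa/2$. By \eqref{eq:deligne} and \eqref{eq:ends} we have $\|\tau_qv\|\le3$. So the first two terms on the right have total integral at most $36\delta^2+3cC<\kappa/4$.

For the third term write $\beta(r)=\int\tilde\beta(t)r^{it}dt$, where $\tilde\beta$ is a Schwartz function. The term becomes
\begin{equation*}
2\int\tilde\beta(t)\,G^{1-it}\,q^{-it/2}\tau_q(v^{1+it})\,dt .
\end{equation*}
Integrate over $S^2$, and average over $q\in(P^2,P^4]$ with weights proportional to $1/q$. If $B_t$ denotes the same average of the operators $q^{-it/2}\tau_q$, the result is at most
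\begin{equation}\label{eq:mellin}
2C\int|\tilde\beta(t)|\,\|B_t(v^{1+it})\|\,dt .
\end{equation}
The norm here is at most $3$ for all $t$. Fix $t_0,\e>0$. By Lemma \ref{sieve}, for all $|t|\le t_0$ outside a set of measure $o(1)$, every eigenvalue of $B_t$ in degrees $[1,Q^4]$ has size at most $\e$. For these $t$ the norm is at most $\e+o(1)$, by \eqref{eq:ends}. Since $t_0$ and $\e$ are arbitrary, \eqref{eq:mellin} is $o(1)$. This contradicts \eqref{eq:three}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonconc}]
The function $|\Phi_\vp|$ is $\OO^\times$-invariant, and the triangle inequality gives $|\lambda_\vp(m)||\Phi_\vp|\le\tau_m|\Phi_\vp|$. From $\lambda_\vp(p)^2-\lambda_\vp(p^2)=1$ we get $|\lambda_\vp(p)|+|\lambda_\vp(p^2)|\ge1$. So $|\Phi_\vp|$ satisfies \eqref{eq:sub}.

Let $k(x,y)=c_Q(1-Qd(x,y))_+$, where $c_Q\asymp Q$ is chosen to make $\int k(x,y)^2dx=1$. Put $u(x)=\|k(x,\cdot)\Phi_\vp\|_2$. Then $\|u\|_2=1$, and $u$ has Lipschitz constant $O(Q^2)$. As $k$ is rotation invariant, Minkowski's inequality shows that $u$ also satisfies \eqref{eq:sub}.

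Doubling the radii of the caps gives a set $A'$ of measure at most $Q^{-\eta}$. Then
\begin{equation*}
\mu_\vp(A)\le\int_{A'}u^2\le Q^{-\eta/3}+\int_{\{u>Q^{\eta/3}\}}u^2,
\end{equation*}
and Lemma \ref{key} finishes the proof.
\end{proof}

\section{Ultraspherical expansions and restriction to a mirror}\label{restriction}

\emph{From now on $\vp$ runs through a sequence of Hecke eigenfunctions with $l\to\infty$. We assume that its parity under each of the nine reflections is constant, and that $\mu_\vp$ converges weakly to a probability measure $\mu$.}

Fix a mirror $\gamma$ with unit normal $\n$. Away from $\pm\n$ we use the coordinates $(\theta,\xi)\in\T\times(-1,1)$, where $\T=\R/2\pi\Z$, $\theta$ is the longitude about $\n$, and $\xi=\langle x,\n\rangle$. Let $Y_l^m$, $|m|\le l$, be the usual orthonormal basis of $\HH_l$ about $\n$, with the Condon--Shortley signs. The classical formulas below can be found in \cite[Chapters 4 and 5]{VMK}.

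For $F=\sum a_mY_l^m$ we have
\begin{equation}\label{eq:husimi}
|\Phi_F(\theta,\xi)|=\sqrt{2l+1}\,\Big|\sum_ma_m\beta_m(\xi)e^{im\theta}\Big|,
\end{equation}
where $\beta_m\geq0$ and
\begin{equation*}
\beta_m(\xi)^2=\binom{2l}{l+m}\Big(\frac{1+\xi}2\Big)^{l+m}\Big(\frac{1-\xi}2\Big)^{l-m}.
\end{equation*}
Put $\Pi=\frac{(l+m-1)!!\,(l-m-1)!!}{(l+m)!!\,(l-m)!!}$. On the mirror $\xi=0$,
\begin{align*}
Y_l^m&=i^{l+m}\sqrt{(2l+1)\Pi}\;e^{im\theta},&\partial_\xi Y_l^m&=0&&(l+m\text{ even}),\\
\partial_\xi Y_l^m&=i^{l+m-1}\sqrt{(2l+1)/\Pi}\;e^{im\theta},&Y_l^m&=0&&(l+m\text{ odd}).
\end{align*}
Call $m$ \emph{admissible} if $l+m$ has the parity of $\vp$ under the reflection. Only admissible $m$ occur in the expansion of $\vp$.

Let $\gamma(\theta)$ be the point of the mirror with longitude $\theta-\pi/2$. Define $\RR:\HH_l\to L^2(\T)$ and a weight $\omega$ by
\begin{align*}
\RR F&=c_+F\circ\gamma,&\omega(\xi)&=(1-\xi^2)^{-1/2}&&(\vp\text{ even}),\\
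\RR F&=c_-l^{-1}(\partial_\xi F)\circ\gamma,&\omega(\xi)&=(1-\xi^2)^{1/2}&&(\vp\text{ odd}).
\end{align*}
By Stirling's formula we can choose the constants $c_\pm>0$ so that, for admissible $m$,
\begin{equation}\label{eq:R}
\RR Y_l^m=\zeta_l\,y_m\frac{e^{im\theta}}{\sqrt{2\pi}},\qquad|\zeta_l|=1,\quad y_m=\omega(m/l)^{1/2}+o(1).
\end{equation}
The error is uniform for $m/l$ in compact subsets of $(-1,1)$, and $y_m\ll l$ for all $m$. The function $f=\RR\vp$ is a positive multiple of the trace of $\vp$.

For $\sigma\in C_c^\infty(\T\times(-1,1))$, let $\Op(\sigma)$ be the operator on $L^2(\T)$ that sends $e^{im\theta}$ to $\sigma(\theta,m/l)e^{im\theta}$. We use its standard properties \cite[Chapters 4 and 5]{ZW}. Its norm is at most $\sup|\sigma|+o(1)$. Products and adjoints correspond to products and conjugates of symbols, up to $O(1/l)$ in norm. Its kernel is
\begin{equation}\label{eq:local}
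\ll_N l\,(1+l|\theta-\theta'|)^{-N}.
\end{equation}
For real $b\in C_c^\infty(-1,1)$ we write $f_b=\Op(b)f$. By \eqref{eq:R}, $\|f_b\|\ll_b1$.

\begin{lemma}\label{dictionary}
Fix $b$, $\sigma$ and $\eta\in(0,1/2)$.
\begin{enumerate}
\item $\langle\Op(\sigma)f_b,f_b\rangle\to\int\sigma\,b^2\omega\,d\mu$.
\item If $\Omega\subset\T$ is a union of $O(l^{1/2-\eta})$ arcs of length at most $l^{-1/2}$, then $\int_\Omega|f_b|^2\to0$.
\item If $Z\subset\T\times(-1,1)$ is the zero set of a polynomial in $\cos\theta$, $\sin\theta$, $\xi$ that does not vanish identically, then $\mu(Z)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Fourier expansion we may take $\sigma=e^{ik\theta}c(\xi)$ with $k$ fixed. Write $\vp=\sum a_mY_l^m$ and $c_1=cb^2\omega$. By \eqref{eq:R}, the inner product is $\sum_ma_m\bar a_{m+k}c_1(m/l)+o(1)$. By \eqref{eq:husimi},
\begin{equation*}
\int\sigma\,b^2\omega\,d\mu_\vp=\sum_ma_m\bar a_{m+k}\,\frac{2l+1}2\int_{-1}^1c_1\beta_m\beta_{m+k}\,d\xi .
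\end{equation*}
Now $\frac{2l+1}2\beta_m^2\,d\xi$ is a probability measure with mean $m/(l+1)$ and variance $O(1/l)$. Also
\begin{equation*}
\frac{\beta_{m+1}^2}{\beta_m^2}=\frac{(l-m)(1+\xi)}{(l+m+1)(1-\xi)}.
\end{equation*}
So the coefficient of $a_m\bar a_{m+k}$ is $c_1(m/l)+o(1)$, uniformly in $m$.

(2) Let $h=1_\Omega f_b$, with coefficients $\hat h(m)$ in the basis $e^{im\theta}/\sqrt{2\pi}$. Put $b_1=b\,\omega^{1/2}$ and $F=\sum_{|m|\le l}b_1(m/l)\hat h(m)Y_l^m$. Then $\|F\|\ll1$, and
\begin{equation*}
\int_\Omega|f_b|^2=|\langle\vp,F\rangle|+o(1)\le\int_{S^2}|\Phi_\vp||\Phi_F|+o(1).
\end{equation*}
For fixed $\xi$, the sum in \eqref{eq:husimi} for $F$ is a constant times the convolution of $h$ with $k_\xi(\theta)=\sum_mb_1(m/l)\beta_m(\xi)e^{im\theta}$. If $\xi$ lies outside a fixed small neighborhood of the support of $b$, all the terms of $k_\xi$ are exponentially small. Otherwise Stirling's formula shows that the $j$th derivative of $b_1(m/l)\beta_m(\xi)$ in the real variable $m$ is $O_j(l^{-j/2})$. Summation by parts then gives $k_\xi(\theta)\ll_jl\,(l^{1/2}|\theta|)^{-j}$.

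So $\Phi_F=O(l^{-\infty})$ unless $\theta$ is within $l^{-1/2+\eta/2}$ of $\Omega$. The remaining part of $S^2$ is covered by $O(l^{1-\eta/2})$ caps of radius $l^{-1/2}$. Its $\mu_\vp$-measure tends to zero by Proposition \ref{nonconc}, and we conclude by the Cauchy--Schwarz inequality.

(3) A compact subset of $Z$ is covered by $O(Q)$ open caps of radius $1/Q$. Apply Proposition \ref{nonconc} with a large fixed $Q$, and let $l\to\infty$.
\end{proof}

\section{Kernel estimates}\label{kernel}

This section contains the uncertainty principle. We first recall refined decoupling. Let $\Theta(z,y)$ be smooth and real for $z$ in a small square $U\subset\R^2$ and $y$ in a small interval $V$. Let $a\in C_c^\infty(U\times V)$, and suppose that
\begin{equation}\label{eq:CS}
|\det(\nabla_z\Theta_y,\nabla_z\Theta_{yy})|\gg1 .
\end{equation}
For a large parameter $K$ put $Sw(z)=\int e^{iK\Theta(z,y)}a(z,y)w(y)\,dy$. The constants below are uniform when $\Theta$ and $a$ range over bounded subsets of $C^\infty$ and \eqref{eq:CS} holds uniformly.

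Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Cutting $w\in L^2(V)$ into pieces of length $K^{-1/2}$ and expanding each piece in a Fourier series gives
\begin{equation*}
w=\sum_Tc_Tw_T,\qquad w_T(y)=K^{1/4}\chi(K^{1/2}(y-y_T))e^{-iKv_Ty},
\end{equation*}
where $y_T,v_T\in K^{-1/2}\Z$ and $\sum|c_T|^2\ll\|w\|^2$. Integration by parts gives
\begin{equation}\label{eq:packet}
Sw_T(z)\ll_NK^{-1/4}\big(1+K^{1/2}|\Theta_y(z,y_T)-v_T|\big)^{-N}.
\end{equation}
We identify the index $T$ with the tube $\{z\in U:|\Theta_y(z,y_T)-v_T|\le K^{-1/2+\e}\}$.

The next Theorem is due to Guth, Iosevich, Ou and Wang \cite[Theorem 4.2]{GIOW} when $\Theta$ is linear in $z$, and to Iosevich, Liu and Xi \cite[Section 5]{ILX} for variable coefficients. For operators of the present form see also \cite{GWX} and \cite[Section 3]{BHR}.

\begin{thm}[Refined decoupling]\label{decoupling}
Let $\W$ be a set of tubes, with $c\le|c_T|\le2c$ for $T\in\W$. Suppose that each point of $Y\subset U$ lies in at most $M\ge1$ of these tubes. Then
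\begin{equation*}
\int_Y\Big|\sum_{T\in\W}c_TSw_T\Big|^6\ll_\e K^{O(\e)}M^2\,|\W|\,c^6K^{-2}.
\end{equation*}
\end{thm}

The Theorem is usually stated with $Y$ a union of squares of side $K^{-1/2}$, and with $\sum\|c_TSw_T\|_6^6$ on the right. The form above follows on halving the width of the tubes and using $\|Sw_T\|_6^6\ll K^{-2}$. The following consequence was drawn by Carbery, Iliopoulou and Wang \cite{CIW} for phases linear in $z$, and we repeat their argument.

\begin{lemma}\label{weighted}
Let $\delta\ge K^{-2}$. Suppose that $X\subset U$ meets each set $\{z:|\Theta_y(z,y)-v|\le K^{-1/2}\}$ in measure at most $\delta K^{-1/2}$. Then
\begin{equation*}
\int_X|Sw|^2\ll_\e K^{-1+\e}\delta^{2/3}\|w\|^2 .
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{eq:packet}, the empty tubes and the tubes with $|c_T|\le K^{-10}\|w\|$ are negligible. Split the others into $O(\log K)$ families $\W$ as in Theorem \ref{decoupling}, and fix one family. The points that lie in none of its tubes are negligible too.

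For dyadic $M$, let $Y$ be the set of points of $X$ that lie in at least $M$ and fewer than $2M$ tubes. Then $M|Y|\le\sum_T|X\cap T|\ll|\W|\delta K^{-1/2+\e}$. H\"older's inequality gives
\begin{align*}
\int_Y\Big|\sum_{T\in\W}c_TSw_T\Big|^2&\ll K^{O(\e)}\Big(\frac{|\W|\delta}{MK^{1/2}}\Big)^{2/3}\Big(\frac{M^2|\W|c^6}{K^2}\Big)^{1/3}\\
&=K^{-1+O(\e)}\delta^{2/3}|\W|c^2 .
\end{align*}
Since $|\W|c^2\ll\|w\|^2$, it remains to sum over $M$ and $\W$.
\end{proof}

\begin{lemma}[An uncertainty principle]\label{uncertainty}
Let $\Psi(x,y)$ be smooth and real near a compact subset of $\R^2$ on which
\begin{equation}\label{eq:curved}
\Psi_{xy}\ne0,\qquad\Psi_{xy}\Psi_{xxyy}-\Psi_{xyy}\Psi_{xxy}\ne0 .
\end{equation}
Let $a=a_l$ be supported in this compact set and bounded in $C^\infty$, and put
\begin{equation*}
\mathcal Th(y)=l^{1/2}\int e^{il\Psi(x,y)}a(x,y)h(x)\,dx .
\end{equation*}
Let $l^{-1/2}\le\rho\le1$. Suppose that $h$ vanishes outside $E\subset\R$, and that
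\begin{equation*}
|E\cap J|\le\rho|J|,\qquad\int_J|h|^2\le|J|
\end{equation*}
for every interval $J$ of length $l^{-1/2}$. Then for every set $E'$ of measure $O(\rho)$,
\begin{equation*}
\int_{E'}|\mathcal Th|^2\ll_\e l^{1/2+\e}\rho^{7/6}.
\end{equation*}
\end{lemma}

\begin{proof}
By a partition of unity we may assume that the support of $a$ has small diameter, and that $E$ lies in a short interval. The integral equals $l\iint h(x')\overline{h(x)}\,\mathcal S(x,x')\,dx\,dx'$, where
\begin{equation*}
\mathcal S(x,x')=\int_{E'}e^{il(\Psi(x',y)-\Psi(x,y))}a(x',y)\overline{a(x,y)}\,dy .
\end{equation*}
We have $\mathcal S\ll\rho$ and $\int_J|h|\le\rho^{1/2}|J|$. So the region $|x-x'|\le l^{-1/2}$ contributes $O(l^{1/2}\rho^2)$.

Now consider a dyadic region $r\le|x-x'|\le2r$, where $r\ge l^{-1/2}$ is small. Write $x'=x+rs$, $z=(x,s)$ and $K=lr$. On each of $O(1)$ pieces of the range $1\le|s|\le2$, the function $\mathcal S$ has the form $S1_{E'}$, with phase
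\begin{equation*}
\Theta(z,y)=\frac{\Psi(x+rs,y)-\Psi(x,y)}r=s\Psi_x(x,y)+O_{C^\infty}(r).
\end{equation*}
The determinant in \eqref{eq:CS} is $s(\Psi_{xxy}\Psi_{xyy}-\Psi_{xy}\Psi_{xxyy})+O(r)$. So \eqref{eq:CS} holds uniformly in $r$.

Let $X=\{(x,s):x\in E,\ x+rs\in E\}$. We have $\partial_s\Theta_y=\Psi_{xy}(x',y)\ne0$. Thus for fixed $x$, $y$ and $v$, the condition $|\Theta_y-v|\le K^{-1/2}$ confines $x'$ to an interval of length $O(rK^{-1/2})=O(l^{-1/2})$. The values of $s$ for which also $x'\in E$ have measure $O(\rho l^{-1/2}/r)=O(\rho r^{-1/2}K^{-1/2})$. Since $|E|\ll\rho$, Lemma \ref{weighted} applies with $\delta\asymp\rho^2r^{-1/2}$. It gives
\begin{equation*}
\iint_{\substack{x,x'\in E\\ r\le|x-x'|\le2r}}|\mathcal S|^2\,dx\,dx'\ll rK^{-1+\e}\delta^{2/3}\rho\ll l^{-1+\e}\rho^{7/3}r^{-1/3}.
\end{equation*}
The integral of $|h(x)h(x')|^2$ over the same region is $O(r)$. By the Cauchy--Schwarz inequality the region contributes $O(l^{1/2+\e}\rho^{7/6}r^{1/3})$. Summing over $r$ proves the Lemma.
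\end{proof}

We apply this to the kernel of a rotation acting on $\HH_l$. The notation is that of Section \ref{restriction}.

\begin{lemma}\label{rotation}
Let $g$ be a fixed rotation with $g\gamma\ne\gamma$. There is a set $Z_g$ as in Lemma \ref{dictionary}(3) with the following property. Fix $b$, a number $\eta\in(0,1/100)$, and a symbol $\sigma$ whose support avoids $Z_g$. Let $h_0\in L^2(\T)$ depend on $l$. Suppose that for every arc $J$ of length $l^{-1/2}$,
\begin{enumerate}
\item $\int_J|h_0|^2\ll l^\eta|J|$,
\item $J\cap\{h_0\ne0\}$ is covered by $O(l^{1/14-4\eta})$ arcs of length $1/l$.
\end{enumerate}
Then $F=\RR^*\Op(b)\Op(\sigma)h_0$ satisfies $\langle gF,F\rangle\to0$.
\end{lemma}

\begin{proof}
Measure arc length $x$ on $\gamma$ and $y$ on $g\gamma$ from a point where the two circles meet. Thus $x$ and $y$ are translates of $\theta$. The distance $d=d(x,y)$ between the corresponding points satisfies
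\begin{equation*}
\cos d=\cos x\cos y+c\sin x\sin y
\end{equation*}
for a constant $c\in(-1,1)$. Put $s=\sqrt{1-c^2}$, and let $Z_g$ be the zero set of
\begin{equation*}
\sin x\,\big[4s^2\xi^2(1-\xi^2)\cos^2x-c^2(2\xi^2-1)^2\big].
\end{equation*}

We first check that $d$ satisfies \eqref{eq:curved} wherever $|d_x|<1$ and $(x,d_x)\notin Z_g$. Write $\xi=d_x$. Differentiating the formula for $\cos d$ gives
\begin{equation*}
\xi\sin d=\sin x\cos y-c\cos x\sin y,\qquad(1-\xi^2)\sin^2d=s^2\sin^2y .
\end{equation*}
So $\sin y\ne0$. If $\varsigma$ is its sign, then
\begin{equation*}
\frac{\xi}{\sqrt{1-\xi^2}}=\frac\varsigma s\,(\sin x\cot y-c\cos x).
\end{equation*}
Differentiating in $y$ shows that $d_{xy}\ne0$. Differentiating in $x$ shows that $d_{xx}=H(x,d_x)$, where
\begin{equation*}
H(x,\xi)=\xi(1-\xi^2)\cot x+\frac{\varsigma c}{s\sin x}(1-\xi^2)^{3/2}.
\end{equation*}
Hence $d_{xy}d_{xxyy}-d_{xyy}d_{xxy}=H_{\xi\xi}\,d_{xy}^3$. Finally,
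\begin{equation*}
H_{\xi\xi}=-6\xi\cot x+\frac{3\varsigma c\,(2\xi^2-1)}{s\sin x\sqrt{1-\xi^2}}
\end{equation*}
does not vanish outside $Z_g$.

Let $h=\Op(b)\Op(\sigma)h_0$, and let $E$ be the $l^{\eta-1}$-neighborhood of $\{h_0\ne0\}$. By \eqref{eq:local}, $h=O(l^{-\infty})$ outside $E$. For every arc $J$ of length $l^{-1/2}$ we have
\begin{equation}\label{eq:flat}
\int_J|h|^2\ll l^\eta|J|,\qquad|E\cap J|\ll l^{-3/7-3\eta}|J|.
\end{equation}

Now $\langle gF,F\rangle=\langle\RR g\RR^*h,h\rangle$. In the even case the kernel of $\RR g\RR^*$ is $c_+^2(2l+1)p_l(\cos d)$, where $p_l$ is the Legendre polynomial. In the odd case one replaces $c_+$ by $c_-$, and applies $l^{-1}$ times the normal derivative in each of the two variables.

Since $\sigma$ vanishes near the zeros of $\sin x$, the function $h$ is $O(l^{-\infty})$ there. So we may cut the kernel off smoothly to $|\sin x|\gg1$. Then $d$ stays in a compact subset of $(0,\pi)$. On such a set, stationary phase in Laplace's integral for $p_l$ gives the classical expansion $p_l(\cos d)=l^{-1/2}\sum_\pm e^{\pm ild}A_l^\pm(d)$, with $A_l^\pm$ bounded in $C^\infty$. In both cases the kernel therefore has the form
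\begin{equation*}
l^{1/2}\sum_\pm e^{\pm ild(x,y)}a_\pm(x,y),
\end{equation*}
with $a_\pm$ bounded in $C^\infty$.

Choose $\tilde\sigma\in C_c^\infty\big((\T\times(-1,1))\setminus Z_g\big)$ equal to $1$ near the support of $\sigma$. By nonstationary phase, $\Op(\sigma)^*\Op(b)$ sends the function
\begin{equation*}
x\mapsto e^{\pm ild}a_\pm\cdot\big(1-\tilde\sigma(x,\pm d_x)\big)
\end{equation*}
to $O(l^{-\infty})$, uniformly in $y$. So we may multiply $a_\pm$ by $\tilde\sigma(x,\pm d_x)$. As $Z_g$ is invariant under $\xi\mapsto-\xi$, the phases $\pm d$ satisfy \eqref{eq:curved} on the supports of the new amplitudes.

Finally replace $h$ by $1_Eh$, use the Cauchy--Schwarz inequality in $y$, and apply Lemma \ref{uncertainty} with \eqref{eq:flat}. This gives
\begin{equation*}
|\langle gF,F\rangle|^2\ll l^{2\eta}\,l^{1/2+\e}\big(l^{-3/7-3\eta}\big)^{7/6}=l^{\e-3\eta/2},
\end{equation*}
and we take $\e=\eta$.
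\end{proof}

\section{The amplifier}

\begin{prop}[No mass on sparse subsets of a mirror]\label{sparsemass}
Fix a mirror $\gamma$, a real $b\in C_c^\infty(-1,1)$ and $\eta\in(0,1/100)$. If $E\subset\T$ is a union of at most $l^{4/7-5\eta}$ arcs of length $1/l$, then $\int_E|f_b|^2\to0$.
\end{prop}

\begin{proof}
Partition $\T$ into arcs $J$ of length between $l^{-1/2}/2$ and $l^{-1/2}$. Let $\Omega$ be the union of those $J$ that either have $\int_J|f_b|^2>l^{\eta-1/2}$ or meet more than $l^{1/14-4\eta}$ of the arcs of $E$. There are $O(l^{1/2-\eta})$ such $J$, so $\int_\Omega|f_b|^2\to0$ by Lemma \ref{dictionary}(2). The function $h_0=1_{E\setminus\Omega}f_b$ satisfies the hypotheses of Lemma \ref{rotation}. It remains to show that $\|h_0\|\to0$.

Fix a large $L$. The implied constants below do not depend on $L$. Let $Z$ be the union of the sets $Z_g$, where $g$ runs over the rotations that come from elements of $\OO$ of norm at most $L^4$ and do not preserve $\gamma$. By Lemma \ref{dictionary}(3) there is a symbol $0\le\sigma\le1$, supported away from $Z$, with $\int(1-\sigma)^2b^2\omega\,d\mu\le1/L$. Lemma \ref{dictionary}(1) then gives $\|f_b-\Op(\sigma)^*f_b\|^2\le1/L+o(1)$.

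Put $F=\RR^*\Op(b)\Op(\sigma)h_0$. For large $l$ we have $\|F\|\ll1$ by \eqref{eq:R}, and
\begin{equation}\label{eq:test}
\|h_0\|^2=\langle f_b,h_0\rangle=\langle\vp,F\rangle+O(L^{-1/2}).
\end{equation}

Let $\mathcal L$ be the set of odd primes up to $L$, and let
\begin{equation*}
A=\sum_{p\in\mathcal L}\big(\lambda_\vp(p)\tau_p-\tau_{p^2}\big).
\end{equation*}
Then $A$ is self-adjoint and $A\vp=|\mathcal L|\vp$. By \eqref{eq:recursion} and \eqref{eq:deligne} we have $A^2=\sum_mc_m\tau_m$, where $c_1\ll L$ and $c_m\ll1$ for $m>1$. Moreover $c_m=0$ unless $m$ divides $p^2q^2$ for some $p,q\in\mathcal L$. Since $\OO(m)$ is closed under conjugation,
\begin{equation*}
|\mathcal L|^2|\langle\vp,F\rangle|^2\le\langle A^2F,F\rangle\ll\sum_m\frac{|c_m|}{\sqrt m}\sum_{g\in\OO(m)}|\langle gF,F\rangle| .
\end{equation*}
The finitely many terms with $g\gamma\ne\gamma$ tend to zero by Lemma \ref{rotation}.

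If $g\gamma=\gamma$, then the quaternion $g$ commutes or anticommutes with $\n$. It then lies in one of two fixed lattices of rank two, so there are $O_\e(m^\e)$ such $g$ of norm $m$. These terms contribute
\begin{equation*}
\ll L+\Big(\sum_{p\le L}p^{-1/2+\e}\Big)^2\ll L^{1+2\e}.
\end{equation*}
As $|\mathcal L|\gg L/\log L$, we obtain $|\langle\vp,F\rangle|^2\ll L^{-1/2}+o(1)$. By \eqref{eq:test}, $\limsup\|h_0\|^2\ll L^{-1/4}$, and $L$ was arbitrary.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{total}}

The Corollary follows from the Theorem because $|\B_l|=l/6+O(1)$. In view of Lemma \ref{topology}, the Theorem is a consequence of the following count of sign changes.

\begin{prop}\label{signchanges}
Let $\eta\in(0,1/100)$. If $l$ is large in terms of $\eta$, then the trace of any Hecke eigenfunction of degree $l$ on at least one of the nine mirrors changes sign more than $l^{4/7-7\eta}$ times.
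\end{prop}

\begin{proof}
Suppose that there is a sequence of counterexamples with $l\to\infty$. After passing to a subsequence, we are in the setting of Section \ref{restriction}.

\emph{Step 1: a constraint from each mirror.} Fix a mirror, a unit normal $\n$, and $\xi_0\in[0.57,0.864]$. Let $b\in C_c^\infty(-1/10,1/10)$ be real, even and positive definite. Thus $b(\xi)=\int\check b(s)e^{-is\xi}ds$ for a Schwartz function $\check b\ge0$. We claim that for every smooth $\chi\ge0$ on $\T$,
\begin{equation}\label{eq:constraint}
\int\chi(\theta)\,b(\xi-\xi_0)^2\omega(\xi)\,d\mu\le\frac14\int\chi(\theta)\,b(\xi)^2\omega(\xi)\,d\mu .
\end{equation}

For $k\in\Z$ put
\begin{equation*}
F_k(\theta)=\int f(\theta-s/l)\,\check b(s)\,e^{ik\xi_0s}\,ds .
\end{equation*}
This multiplies the $m$th Fourier coefficient of $f$ by $b(m/l-k\xi_0)$. So $F_0=f_b$ and $F_1=f_{b(\cdot-\xi_0)}$. Also $F_{-1}=\overline{F_1}$, and $F_k=0$ for $|k|\ge2$ because $f$ has degree at most $l$.

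The $l^{\eta-1}$-neighborhood of the sign changes of $f$ lies in a set $E$ as in Proposition \ref{sparsemass}. Let $\theta\notin E$, and suppose for instance that $f\ge0$ within $l^{\eta-1}$ of $\theta$. Integrate $f(\theta-s/l)\check b(s)$ against the nonnegative Fej\'er kernel $\sum_{|k|<l}(1-|k|/l)e^{ik(\xi_0s+\alpha)}$. The range $|s|>l^\eta$ is negligible, since $f\ll l^{O(1)}$. So for all real $\alpha$,
\begin{equation*}
F_0(\theta)+2(1-1/l)\,\Re\big(e^{i\alpha}F_1(\theta)\big)\ge-O(l^{-\infty}).
\end{equation*}
Hence $|F_1|\le(\frac12+o(1))|F_0|+o(1)$, uniformly outside $E$. By Proposition \ref{sparsemass}, $\int_E|F_1|^2\to0$. Therefore $\int\chi|F_1|^2\le\frac14\int\chi|F_0|^2+o(1)$, and Lemma \ref{dictionary}(1) gives \eqref{eq:constraint}.

\emph{Step 2: the constraints are incompatible.} For $r>0$ let
\begin{equation*}
M_r=\max_{x\in S^2}\int e^{-|x-y|^2/r^2}\,d\mu(y)>0,
\end{equation*}
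and let $x_r$ attain the maximum. By Lemma \ref{angle} there are a sequence $r\to0$ and a single normal $\n$ such that the coordinates $(\theta_r,\xi_r)$ of $x_r$ satisfy $\xi_r\in[0.57,0.864]$ and $\xi_r\to\xi_*$. Put $s=\sqrt{1-\xi_*^2}$. Then $s^2\ge1-0.864^2>1/4$.

Restrict $\mu/M_r$ to the square $|\theta-\theta_r|,|\xi-\xi_r|<1/10$. Let $\nu_r$ be its image under
\begin{equation*}
(X,Y)=\big((\theta-\theta_r)/r,\ (\xi-\xi_r)/r\big).
\end{equation*}
Define $\nu_r'$ in the same way, with $0$ in place of $\xi_r$. Every cap of radius $r$ has $\mu$-measure at most $eM_r$. So $\nu_r$ and $\nu_r'$ give uniformly bounded mass to unit squares. In particular the tails of all the Gaussian integrals here are uniformly small, and along a subsequence $\nu_r$ and $\nu_r'$ converge vaguely to measures $\nu$ and $\nu'$.

The round metric is $(1-\xi^2)d\theta^2+(1-\xi^2)^{-1}d\xi^2$. The definition of $M_r$ therefore gives
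\begin{equation}\label{eq:max}
\int e^{-s^2X^2-Y^2/s^2}d\nu=1,\qquad\int e^{-(X-X_0)^2-Y^2}d\nu'\le1\quad(X_0\in\R).
\end{equation}

Let $\chi\ge0$ and $b$ be in $C_c^\infty(\R)$, with $b$ real, even and positive definite. Apply \eqref{eq:constraint} with $\xi_0=\xi_r$ to the functions $\chi((\theta-\theta_r)/r)$ and $b(\xi/r)$. For either parity we have $\omega(0)=1$ and $\omega(\xi_*)\ge s$. In the limit,
\begin{equation*}
s\int\chi(X)b(Y)^2\,d\nu\le\frac14\int\chi(X)b(Y)^2\,d\nu' .
\end{equation*}
Let $\chi$ increase to $e^{-s^2X^2}$. Take $b(Y)=e^{-Y^2/2s^2}b_0(\delta Y)$, where $b_0\in C_c^\infty(\R)$ is even and positive definite with $b_0(0)=1$, and let $\delta\to0$. By dominated convergence, \eqref{eq:max} and $s<1$,
\begin{equation*}
s\le\frac14\int e^{-s^2X^2-Y^2}\,d\nu' .
\end{equation*}
The function $e^{-s^2X^2}$ is the convolution of $e^{-X^2}$ with a positive Gaussian of total mass $1/s$. By \eqref{eq:max}, the last integral is at most $1/s$. Hence $s^2\le1/4$, which is a contradiction.
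\end{proof}

\section{Notation}

\subsection{Relations}
We write $A\ll B$ for $A=O(B)$, and $A\asymp B$ when both $A\ll B$ and $B\ll A$ hold. A quantity is $O(l^{-\infty})$ if it is $O_N(l^{-N})$ for every $N$.

\subsection{Symbols}
\begin{center}
\begin{tabular}{l l}
$\B_l$ & The basis of Hecke eigenfunctions of degree $l$.\\
$\tau_m$, $\lambda_\vp(m)$ & Normalized Hecke operators and their eigenvalues.\\
$\mu_\vp$, $\mu$ & The measure of $\vp$ on oriented great circles, and its limit.\\
$(\theta,\xi)$ & Longitude and height relative to a mirror.\\
$f$, $f_b$ & The normalized trace $\RR\vp$, and $\Op(b)f$.\\
$\omega$ & The weight $(1-\xi^2)^{\mp1/2}$ for even and odd $\vp$.
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{BHR} F. Ballesta-Yag\"ue, J. Hickman and H. Roy, \emph{Oscillatory integral operators of arbitrary signature: beyond the universal estimates}, arXiv:2611.26265.

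\bibitem{BSSP} S. B\"ocherer, P. Sarnak and R. Schulze-Pillot, \emph{Arithmetic and equidistribution of measures on the sphere}, Comm. Math. Phys. 242 (2003).

\bibitem{BS} E. Bogomolny and C. Schmit, \emph{Percolation model for nodal domains of chaotic wave functions}, Phys. Rev. Lett. 88 (2002).

\bibitem{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).

\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. 40 (2024).

\bibitem{DEL} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES 43 (1974).

\bibitem{DK} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).

\bibitem{EICH} M. Eichler, \emph{The basis problem for modular forms and the traces of the Hecke operators}, Lecture Notes in Math. 320, Springer, 1973.

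\bibitem{GWX} C. Gao, S. Wu and Y. Xi, \emph{Sharp microlocal Kakeya--Nikodym estimates for eigenfunctions with applications}, arXiv:2509.01116.

\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).

\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).

\bibitem{ILX} A. Iosevich, B. Liu and Y. Xi, \emph{Microlocal decoupling inequalities and the distance problem on Riemannian manifolds}, Amer. J. Math. 144 (2022); arXiv:1909.05171.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

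\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{JJ} S. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018).

\bibitem{JUNG} J. Jung, \emph{Quantitative quantum ergodicity and the nodal domains of Hecke--Maass cusp forms}, Comm. Math. Phys. 348 (2016).

\bibitem{JY} J. Jung and M. P. Young, \emph{Sign changes of the Eisenstein series on the critical line}, arXiv:1606.07782.

\bibitem{KKL} D. Kelmer, A. Kontorovich and C. Lutsko, \emph{Sign changes along geodesics of modular forms}, arXiv:2409.17248.

\bibitem{KI} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, arXiv:2302.02625.

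\bibitem{KM} E. Kowalski and P. Michel, \emph{Zeros of families of automorphic $L$-functions close to 1}, Pacific J. Math. 207 (2002).

\bibitem{LEWY} H. Lewy, \emph{On the minimum number of domains in which the nodal lines of spherical harmonics divide the sphere}, Comm. Partial Differential Equations 2 (1977).

\bibitem{MAGEE} M. Magee, \emph{Arithmetic, zeros, and nodal domains on the sphere}, Comm. Math. Phys. 338 (2015); arXiv:1310.7977.

\bibitem{MAR} S. Marshall, \emph{Geodesic restrictions of arithmetic eigenfunctions}, Duke Math. J. 165 (2016).

\bibitem{NS} F. Nazarov and M. Sodin, \emph{On the number of nodal domains of random spherical harmonics}, Amer. J. Math. 131 (2009).

\bibitem{NEL} P. D. Nelson, \emph{Quadratic Hecke sums and mass equidistribution}, arXiv:2001.08704.

\bibitem{RAM} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. 152 (2000).

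\bibitem{VMK} D. A. Varshalovich, A. N. Moskalev and V. K. Khersonskii, \emph{Quantum theory of angular momentum}, World Scientific, 1988.

\bibitem{ZENZ} P. Zenz, \emph{Quantitative nodal domain count for Maass forms}, arXiv:2610.31857.

\bibitem{ZW} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
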